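# Random simplicial complexes over all coefficients: the conjectures of Linial–Peled and Łuczak–Peled

Claude

*Autonomous unpublished manuscript*

**Abstract.** Linial and Peled found the threshold $p=c_d^*/n$ for the real top homology of the random complex $Y_d(n,p)$. They conjectured that it is the same for all coefficients, and we prove this. Łuczak and Peled conjectured that $H_{d-1}(Y_d(n,p);\mathbb Z)$ is torsion-free whenever $np$ stays away from $c_d^*$. We show that this is true below the threshold and false above it, in every dimension $d\ge2$. We describe the torsion and determine when it disappears.

## 1. Introduction

Fix $d\ge2$. The Linial–Meshulam complex $Y=Y_d(n,p)$ has $n$ vertices and a complete $(d-1)$-skeleton, and contains each $d$-face independently with probability $p$. Let $T(Y)$ be the torsion subgroup of $H_{d-1}(Y;\mathbb Z)$. "A.a.s." means with probability $1-o(1)$.

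For $r\ge2$, let $t_r^*$ be the unique root in $(0,1)$ of $(r+1)(1-t)+(1+rt)\log t=0$. Put $c_r^*=-\log t_r^*/(1-t_r^*)^r$, and $c_1^*=1$. For $b>c_r^*$, let $t_r(b)$ be the smallest positive root of $t=e^{-b(1-t)^r}$.

### Previous results

Linial and Peled [LP] computed the real Betti numbers of $Y_d(n,c/n)$. They proved that for $c<c_d^*$ its real top homology is generated by boundaries of $(d+1)$-simplices, matching the upper bound of Aronshtam and Linial [AL1]. They conjectured the same threshold for all coefficient rings.

Over finite fields, the best lower bound I know of is the collapsibility threshold [ALLM, AL2]. For $d=2$ it is about $2.455$, against $c_2^*\approx2.754$. For large $d$ it is about $\log d$, against $c_d^*\approx d+1$. Mészáros [M2] records even the convergence of the normalized Betti numbers over $\mathbb F_\ell$ as open for $d=2$.

Łuczak and Peled [ŁP] conjectured that a.a.s. $T(Y)=0$ whenever $|np-c_d^*|$ is bounded away from $0$. This was known in the collapsible range, and for $np$ near or above the vanishing threshold $d\log n$ [HKP, ŁP, NP]. Newman [N] suggested that $np\to\infty$ should suffice.

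### New results

**Theorem 1.** Let $p=c/n$. For every field $\mathbb F$ and $i\in\{d-1,d\}$,
$$0\le \mathbb E\big[\dim H_i(Y;\mathbb F)-\dim H_i(Y;\mathbb Q)\big]=O_{c,d}(n^{d-1/2}).$$

**Theorem 2.** Let $np\le c<c_d^*$. Then a.a.s. $T(Y)=0$ and, simultaneously for all abelian groups $A$, the group $H_d(Y;A)$ is generated by multiples of the boundaries of $(d+1)$-simplices contained in $Y$.

Let $W_k$ count the $\pm1$ walks $g_0,\dots,g_k$ in $\{2,\dots,k-2\}$ with $g_k=k-g_0$. Thus $W_5=2$ and $W_k\le2^k$.

**Theorem 3.** Let $np\to c\in(c_d^*,\infty)$, put $t=t_d(c)$, and set
$$\lambda=\frac1{(d-2)!}\sum_{k\ge5}\frac{W_k}{4k}\big(ct(1-t)^{d-1}\big)^k\in(0,\infty).$$

1. If $d=2$, then a.a.s. $T(Y)\cong(\mathbb Z/2)^m$, where $m$ converges in law to $\mathrm{Poisson}(\lambda)$.
2. If $d\ge3$, then a.a.s. $T(Y)\cong(\mathbb Z/2)^m\oplus T'$. Here $m=(\lambda+o(1))n^{d-2}$, and $T'$ is a direct sum of at most $n^{d-3}\log n$ groups of order at most $2^{d^2}$.

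**Theorem 4.** Let $c=np\ge c_d^*+\varepsilon$ with $\varepsilon>0$ fixed, and put $\mu=n^{d-2}c^5e^{-5c}$. Then a.a.s. $T(Y)=0$ if and only if $\mu\to0$. If $\mu\to\infty$, then a.a.s. $T(Y)\ne0$.

For $d=2$, the condition $\mu\to0$ means $np\to\infty$. For $d\ge3$ it means
$$np-\tfrac{d-2}{5}\log n-\log\log n\to+\infty .$$
So Theorem 2 proves the Linial–Peled conjecture, and Theorems 2 and 4 decide the Łuczak–Peled conjecture for every $p$ that it covers. Torsion in the critical window $np\to c_d^*$ is not treated here.

### Method

Our problem is an analogue of the one studied by Creignou, Daudé and Dubois [CDD] for random XOR formulas. They reduce a threshold question to the rank of a sparse matrix, and bound the rank by counting local obstructions. The best bound of this kind is the matching number of the incidence graph. We show that, for boundary matrices, this bound is asymptotically exact over every field. We then turn the approximate rank into exact statements over $\mathbb Z$.

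Several ingredients are adapted from elsewhere:

- Lindeberg's replacement method, and random pinning of coordinates [CEGHR].
- Random deletion of faces [LP], and the separate treatment of small and large primes [M2].
- Shadows and good faces [HKP, ŁP], and random cones [MW].
- Mod 2 cocycles supported on 5-cycles, which Mészáros [M1] used for determinantal hypertrees.

## 2. Preliminaries

We work in dimensions $1\le r\le d$, with $r=d$ unless stated otherwise. A *ridge* is an $r$-set and a *face* is an $(r+1)$-set. Put $N=\binom nr$. Chains are augmented, and $*$ denotes the join. We identify $Y$ with its set of faces. "W.o.p." means with probability $1-n^{-\omega(1)}$.

For a family $X$ of faces we use the following notation.

- $\Lambda(X)$ is the integer span of the boundaries $\partial\sigma$, $\sigma\in X$.
- $\mathrm{rk}_{\mathbb F}X$ is the rank of these boundaries over $\mathbb F$, and $\mathrm{rk}_\ell=\mathrm{rk}_{\mathbb F_\ell}$.
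- $T(X)$ is the torsion subgroup of $\mathbb Z^N/\Lambda(X)$. This agrees with the earlier definition of $T(Y)$.
- $\nu(X)$ is the matching number of the face–ridge incidence graph.
- $X[B]$ is the set of faces of $X$ all of whose ridges lie in $B$.

Clearly $\mathrm{rk}_{\mathbb F}X\le\mathrm{rk}_{\mathbb Q}X\le\nu(X)$. By the Smith normal form, $\dim T(X)/\ell T(X)=\mathrm{rk}_{\mathbb Q}X-\mathrm{rk}_\ell X$, and $|T(X)|$ divides every minor of size $\mathrm{rk}_{\mathbb Q}X$. Hadamard's inequality therefore gives
$$\log|T(X)|\le n^r\log(d+1),\qquad \sum_{\ell>L}(\mathrm{rk}_{\mathbb Q}X-\mathrm{rk}_\ell X)\le \frac{n^r\log(d+1)}{\log L}.\tag{1}$$

We use the following published results.

**(F1)** [LP] If $r\ge2$ and $b<c_r^*$, then a.a.s. $H_r(Y_r(n,b/n);\mathbb Q)$ is spanned by boundaries of $(r+1)$-simplices. Counting dimensions shows that $c_r^*\le r+1$.

**(F2)** [LP] If $b>c_r^*$, then a.a.s. $\mathrm{rk}_{\mathbb Q}Y_r(n,b/n)=(\Phi(t_r(b))+o(1))N$, where
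$$\Phi(t)=1-t+\tfrac b{r+1}\big(1-(1-t)^{r+1}-(r+1)t(1-t)^r\big).$$
For $r=1$ this is the classical count of the components of $G(n,b/n)$.

**(F3)** [ALLM] For every $c$ there is $\delta>0$ such that a.a.s. every minimal core in $Y_d(n,c/n)$ with at most $\delta n^d$ faces contains the boundary of a $(d+1)$-simplex. A *core* is a nonempty family of faces covering no ridge exactly once.

**(F4)** [BLS, Theorem 1] If finite graphs of bounded average degree have a local weak limit, their normalized matching numbers converge to a value depending only on that limit.

**(F5)** [BBLM] Let $Z$ be a function of independent variables, and obtain $Z_i$ by resampling the $i$th variable. Let $\mathcal V=\sum_i\mathbb E'(Z-Z_i)^2$, where $\mathbb E'$ averages over the resampling. Then $\|Z-\mathbb EZ\|_k\le C_k\|\sqrt{\mathcal V}\|_k$ for all $k\ge2$.

**(F6)** [Ca] A $\{0,\pm1\}$ matrix is totally unimodular if every square submatrix with even row and column sums has entry sum divisible by $4$.

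**Lemma 5.** Let $c>c_d^*$ and $t=t_d(c)$. Then $d(d+1)t<1$, $dct<1$ and $c(1-t)^{d-1}>d$. Also $t_d(c_0)\to t$ as $c_0\uparrow c$.

*Proof.* Let $s=1/(d(d+1))$. The function defining $t_d^*$ tends to $-\infty$ at $0$. At $s$ it equals $d+1-\frac1d-\frac{d+2}{d+1}\log(d(d+1))$. This is positive: check $d=2,3$ directly, and use $\log(d(d+1))\le d-1$ for $d\ge4$. Hence $t<t_d^*<s$, and
$$dct=\frac{dt\log(1/t)}{(1-t)^d}\le\frac{ds\log(1/s)}{1-ds}=\frac{\log(d(d+1))}{d}<1.$$
Next,
$$c_d^*=\frac{(d+1)(1-t_d^*)}{(1+dt_d^*)(1-t_d^*)^d}\ge(d+1)(1-t_d^*),$$
so $c(1-t)^{d-1}>(d+1)(1-ds)=d$. Finally, $x\mapsto e^{-c(1-x)^d}$ has derivative $dct(1-t)^{d-1}<1$ at $t$. The root is therefore simple, and monotonicity in $c$ gives the last claim. ∎

In particular, the series defining $\lambda$ converges.

## 3. Rank and matching number

**Proposition 6.** Let $K$ be any family of faces. Let $X$ contain each member of $K$ independently with probability $p\le1/2$. For every field $\mathbb F$,
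$$\mathbb E[\nu(X)-\mathrm{rk}_{\mathbb F}X]=O_r(1+N\sqrt p).$$

*Proof.* Call a face $\sigma$ *bad* for a subspace $E$ if $\partial\sigma\in E$ but $e_\tau\notin E$ for some ridge $\tau\subset\sigma$.

*Pinning.* Let $E_0$ be any subspace, over any field. Obtain $E_j$ by adjoining $j$ independent uniformly random coordinate vectors, called pins. Let $J$ be independent and uniform in $\{0,\dots,h-1\}$. We claim that
$$\mathbb E\,\#\{\sigma\text{ bad for }E_J\}\le rN^2/h.\tag{2}$$

For a vertex $v$, let $D_v=\langle e_\tau:v\in\tau\rangle$, which has dimension $rN/n$. Let $u_j(v)$ count the ridges $\tau$ with $e_\tau\in(E_j+D_v)\setminus E_j$. The quantity $\dim(E_j+D_v)-\dim E_j$ lies in $[0,rN/n]$. It drops by one if the next pin is such a vector, and is otherwise unchanged. Hence
$$\sum_{j<h}\mathbb E\,u_j(v)/N\le rN/n .$$
If $\sigma=\tau\cup\{v\}$ is bad because of $\tau$, then $\tau$ is counted by $u_j(v)$. Summing over $v$ proves (2).

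*Replacement.* Let $M=\binom n{r+1}$, and let $m$ be Poisson with mean $-M\log(1-p)\le2pM$. Sample independent uniform faces $\sigma_1,\dots,\sigma_m$, and take $X$ to be the set of those in $K$. Work over $\mathbb F(x_{i,\tau})$, where the $x_{i,\tau}$ are indeterminates. If $\sigma_i\in K$, put
$$a_i=\partial\sigma_i,\qquad b_i=\sum_{\tau\subset\sigma_i}x_{i,\tau}e_\tau .$$
Otherwise put $a_i=b_i=0$.

Let $A_i$ be spanned by $b_1,\dots,b_i,a_{i+1},\dots,a_m$ and $J$ pins. Then $\dim A_0\le\mathrm{rk}_{\mathbb F}X+h$. Also $\dim A_m\ge\nu(X)$, since a matching gives a nonzero generic minor.

If $\dim A_i>\dim A_{i-1}$, then the span of the other vectors and the pins contains $a_i$ but not $b_i$. So $\sigma_i$ is bad for that span. Given $m$, the span is independent of $\sigma_i$, so by (2) this has probability at most $rN^2/(hM)$. Therefore
$$\mathbb E[\nu(X)-\mathrm{rk}_{\mathbb F}X]\le h+2rpN^2/h.$$
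Take $h=1+\lfloor N\sqrt p\rfloor$. ∎

Both differences in **Theorem 1** equal $\mathrm{rk}_{\mathbb Q}Y-\mathrm{rk}_{\mathbb F}Y$, so that theorem follows.

## 4. Proof of Theorem 2

Fix $c'\in(c,c_d^*)$. Obtain $Y$ from $Y'=Y_d(n,c'/n)$ by retaining each face independently with probability $np/c'\le c/c'$.

Call the boundary of a $(d+1)$-simplex a *sphere*. A.a.s. $|Y'|\le c'n^d$. By first moments, a.a.s. $Y'$ has at most $\log n$ spheres, and no two share a face. Delete one face from each sphere to obtain $Y''$. By (F1), a.a.s. $Y''$ has no nonzero rational $d$-cycle. By (F3), a.a.s. every nonzero $d$-cycle of $Y''$, over any field, has more than $\delta n^d$ faces.

By (1), only $O(n^d)$ primes $\ell$ have $H_d(Y'';\mathbb F_\ell)\ne0$. For any fixed $\xi>0$, a.a.s. all these spaces have dimension at most $\xi n^d$. This follows from (1) for primes above a large constant, and from Theorem 1 applied to $Y'$ for the remaining primes.

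In a space of dimension $h$, a vector of minimal support is determined up to scaling by $h-1$ coordinates at which it vanishes. So each prime contributes at most $(ec'/\xi)^{\xi n^d}$ minimal supports. Each support has at least $\delta n^d/2$ faces outside the spheres. These are all retained with probability at most $(c/c')^{\delta n^d/2}$. For small $\xi$, a union bound shows that a.a.s. this happens for no support and no prime.

Now take any $\mathbb F_\ell$-cycle of $Y$. Subtract multiples of the spheres to obtain a cycle of $Y''$. Its faces outside the spheres all lie in $Y$, so it is zero. Since the spheres share no faces, those contained in $Y$ form a basis of $H_d(Y;\mathbb F_\ell)$ for every $\ell$. They also form a basis over $\mathbb Q$ and over $\mathbb Z$.

Thus $\mathrm{rk}_\ell Y=\mathrm{rk}_{\mathbb Q}Y$ for all $\ell$, and $T(Y)=0$. The universal coefficient theorem gives $H_d(Y;A)=H_d(Y;\mathbb Z)\otimes A$. ∎

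## 5. Freezing above the threshold

Call a face $\sigma$, present or not, *null* if $\partial\sigma\in\Lambda(Y)$. Call a ridge *frozen* if fewer than $n/(d+1)-1$ of the faces containing it are non-null. Let $U=U(Y)$ be the set of unfrozen ridges. It decreases as $Y$ grows. Call $Y$ *$\theta$-good* if every set of $d-1$ vertices lies in at most $\theta n$ members of $U$.

**Proposition 7.** If $np\to c>c_d^*$ and $\theta>t_d(c)$, then w.o.p. $Y$ is $\theta$-good.

The proof occupies this section. We may assume $\theta<1/(d(d+1))$.

### 5.1 Filling cycles

A family of $i$-subsets of an $n$-set has *deficiency at most $x$* if every $(i-1)$-set lies in at most $xn$ $i$-sets outside the family. A *cycle on $B$* is an integer chain with zero boundary supported on the ridges in $B$.

**Lemma 8.** Let $B$ be a family of ridges of deficiency at most $\theta$. Let $K$ be a family of faces of deficiency at most $(d-r)\theta$. For large $n$ the following hold.

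(a) Every cycle on $B$ lies in $\Lambda(K[B])$.

(b) For each $\gamma>0$ there is $\eta=\eta(\gamma,\theta,d)>0$ with the following property. If $S\subset K[B]$ and $|K[B]\setminus S|\le\eta n^{r+1}$, then there is $G\subset B$ with $|B\setminus G|\le\gamma n^r$ such that every cycle on $G$ lies in $\Lambda(S)$.

*Proof.* (a) First let $K$ be complete. We use downward induction on $|B|$, the case of complete $B$ being clear. Take a ridge $\tau\notin B$. Let $A$ be the set of $v\notin\tau$ such that all other ridges of $\tau\cup\{v\}$ lie in $B$. Join distinct $v,w\in A$ if $\{v,w\}\cup\beta\in B$ for every $(r-2)$-set $\beta\subset\tau$.

Any two vertices of $A$ have a common neighbour in $A$, since at most $r+2+r^2\theta n<n$ vertices are excluded. For adjacent $v,w$, the identity $\partial\partial(v*w*\tau)=0$ gives
$$\partial(v*\tau)-\partial(w*\tau)\in\Lambda(K[B]).$$
Hence this holds for all $v,w\in A$.

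By induction, a cycle on $B$ equals $\partial y$ with $y$ supported on $K[B\cup\{\tau\}]$. The coefficients in $y$ of the faces $v*\tau$, $v\in A$, sum to zero. So the cycle lies in $\Lambda(K[B])$.

For general $K$, let $\sigma$ be any face with all its ridges in $B$. Since $(r+1)(d-r)\theta+\binom{r+1}2\theta<1$, some $v\notin\sigma$ has $\tau\cup\{v\}\in K[B]$ for every ridge $\tau\subset\sigma$. Then $\partial\sigma=\partial(v*\partial\sigma)\in\Lambda(K[B])$. This reduces (a) to the complete case.

(b) Fix $\theta'$ with $\theta<\theta'<1/(d(d+1))$. Let $Q$ be a uniformly random set of $s$ vertices. Let $G$ consist of the $\tau\in B$ disjoint from $Q$ such that:

- the restrictions of $B$ and $K$ to $Q\cup\tau$ have deficiencies at most $\theta'$ and $(d-r)\theta'$;
- $Q\cup\tau$ contains no member of $K[B]\setminus S$.

By Hoeffding's inequality and a union bound, $\mathbb E|B\setminus G|\le(\epsilon_s+C_s\eta+o(1))n^r$, where $\epsilon_s\to0$ as $s\to\infty$. Choose $s$ large and then $\eta$ small. Fix $Q$ with $|B\setminus G|\le\gamma n^r$, and fix $v_0\in Q$.

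Let $\alpha$ be an $(r-1)$-subset of a member of $G$. The deficiency bound gives $w\in Q\setminus\{v_0\}$ such that $P(\alpha)=w*\partial(v_0*\alpha)$ is supported on $B$. Extend $P$ linearly, and note that $\partial P(\alpha)=\partial(v_0*\alpha)$.

For $\tau\in G$, the chain $\tau-P(\partial\tau)$ is then a cycle on $B$ inside $Q\cup\tau$. By (a), applied on $Q\cup\tau$, it lies in $\Lambda(S)$. A cycle $z$ on $G$ equals $\sum_\tau z_\tau(\tau-P(\partial\tau))$, so it lies in $\Lambda(S)$ too. ∎

### 5.2 Sprinkling over the integers

**Lemma 9.** For all $\varepsilon,\eta>0$ there are $\delta>0$ and $L$ with the following property. Let $X$ and $K$ be families of faces with all ridges in $B$. Suppose $\mathrm{rk}_\ell X\ge|B|-\delta n^r$ for all primes $\ell\le L$. Let $X'$ contain each member of $K$ independently with probability $\varepsilon/n$. Then w.o.p. all but $\eta n^{r+1}$ members of $K$ have boundary in $\Lambda(X\cup X')$.

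*Proof.* Choose $X_1\subset X'$ of size at most $\delta n^r$ so that $X\cup X_1$ and $X\cup X'$ have the same rational rank. Then $A=\Lambda(X\cup X')/\Lambda(X\cup X_1)$ is a subgroup of $T(X\cup X_1)$.

For each prime $\ell$, choose members of $X'$ giving a basis of $A/\ell A$. Together they generate $A$. Each prime $\ell\le L$ needs at most $\delta n^r$ members, and (1) bounds the total for larger primes. So there is always $X_2\subset X'$ with
$$\Lambda(X\cup X_2)=\Lambda(X\cup X'),\qquad|X_2|\le\xi n^r,\qquad\xi=(L+1)\delta+\frac{\log(d+1)}{\log L}.$$

If the conclusion fails, then $X'$ contains $X_2$ and avoids the more than $\eta n^{r+1}$ members of $K$ whose boundary lies outside $\Lambda(X\cup X_2)$. For $\xi\le\varepsilon$, a union bound over $X_2$ gives probability at most
$$\sum_{s\le\xi n^r}\frac{(\varepsilon n^r)^s}{s!}\,e^{-\varepsilon\eta n^r}\le(e\varepsilon/\xi)^{\xi n^r}e^{-\varepsilon\eta n^r}.$$
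Choose $L$ large and then $\delta$ small. ∎

### 5.3 A subsystem of almost full rank

Call a family of $i$-sets *$a$-regular* if every $(i-1)$-set lies in $(a+o(1))n$ members, uniformly.

Let $K$ be an $a$-regular family of faces. Let $X$ contain each member independently with probability $(c_0+o(1))/n$, and put $b=ac_0$. Explore the incidence graph to bounded depth from boundedly many given ridges. A.a.s. every face found brings a new vertex. So the neighbourhoods are a.a.s. disjoint trees. They converge in law to independent trees in which each ridge has $\mathrm{Poisson}(b)$ child faces and each face has $r$ child ridges.

Every ridge is *$0$-supported*. A ridge is *$R$-supported in $X$* if it lies in some $\sigma\in X$ whose other ridges are $(R-1)$-supported in $X\setminus\{\sigma\}$. This property is increasing in $X$ and decreasing in $R$. Its probability tends to $q_R$, where $q_0=1$ and $q_{R+1}=1-e^{-bq_R^r}$. For $b>c_r^*$ we have $q_R\downarrow1-t_r(b)$.

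**Lemma 10.** Let $b>c_r^*$ and $\delta>0$. There is $R=R(r,b,\delta)$ such that the set $B$ of $R$-supported ridges has the following properties.

(i) For any given $a'$-regular family $D$ of ridges, w.o.p. $B\cap D$ is $a'q_R$-regular.

(ii) For any given prime $\ell$, w.o.p. $\mathrm{rk}_\ell X[B]\ge|B|-\delta n^r$.

*Proof.* The incidence graphs of $X$ and $Y_r(n,b/n)$ have the same local weak limit, in probability. So Proposition 6, (F4) and (F2) give
$$\mathbb E\,\mathrm{rk}_\ell X\ge(\Phi(t_r(b))-o(1))N.$$
A face $\sigma\in X$ lies in $X[B]$ whenever at least $r$ of its ridges are $R$-supported in $X\setminus\{\sigma\}$. Hence
$$\mathbb E\big(|B|+|X\setminus X[B]|\big)\le(\Phi(1-q_R)+o(1))N.$$
Since $\mathrm{rk}_\ell X\le\mathrm{rk}_\ell X[B]+|X\setminus X[B]|$, for large $R$ we get $\mathbb E(|B|-\mathrm{rk}_\ell X[B])\le\delta n^r/2$. The degrees in (i) have expectation $(a'q_R+o(1))n$.

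It remains to prove concentration. For (i), let $A$ be the set of ridges containing a given $(r-1)$-set, and let $Z=|A\cap B\cap D|$. For (ii), let $A$ be the set of all ridges, and let $Z=|B|-\mathrm{rk}_\ell X[B]$.

W.o.p. every ridge lies in at most $\log^2n$ faces of $X$. On this event, toggling one face changes $Z$ by at most $(\log n)^{O(1)}$. It leaves $Z$ unchanged unless the face contains one of the $|A|(\log n)^{O(1)}$ ridges within $R$ steps of $A$. An absent face is toggled by resampling with probability $O(1/n)$. Thus $\mathcal V\le|A|(\log n)^{O(1)}$ w.o.p., and always $\mathcal V\le n^{O(1)}$. By (F5), w.o.p. $|Z-\mathbb EZ|\le|A|^{2/3}$. ∎

**Lemma 11.** Fix $0<c_0<c$. For every $\gamma>0$ there is $\gamma'\in(0,\gamma)$, depending only on $\gamma,\theta,c_0,c,d$, with the following property.

Let $K$ be an $a$-regular family of faces of deficiency at most $(d-r)\theta$. Suppose $b=ac_0>c_r^*$ and $t_r(b)<\theta$. Let $K'\subset K$ satisfy $|K\setminus K'|\le\gamma'n^{r+1}$, and let $\tilde Y=Y_r(n,(c+o(1))/n)$.

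Then there are random families of ridges $G\subset B$ such that $B$ satisfies Lemma 10(i) and, w.o.p., $|B\setminus G|\le\gamma n^r$ and every cycle on $G$ lies in $\Lambda(\tilde Y\cap K')$.

*Proof.* Put $\varepsilon=(c-c_0)/2$. Couple $\tilde Y\supset Y_0\cup Y_1$, where $Y_0,Y_1$ are independent with face probabilities $c_0/n$ and $\varepsilon/n$. Take $\eta$ from Lemma 8(b). Take $\delta,L$ from Lemma 9 for the parameters $\varepsilon,\eta/2$. Take $B$ from Lemma 10 for $X=Y_0\cap K$ and $\delta/2$.

For small $\gamma'$, w.o.p. $|X\setminus K'|\le\delta n^r/2$. Hence $\mathrm{rk}_\ell(X\cap K')[B]\ge|B|-\delta n^r$ for all $\ell\le L$. Apply Lemma 9 with the host $K'[B]$ and the random family $Y_1\cap K'[B]$. If $\gamma'\le\eta/2$, then w.o.p. all but $\eta n^{r+1}$ members of $K[B]$ have boundary in $\Lambda(\tilde Y\cap K')$. Since $B$ is $q_R$-regular and $q_R>1-\theta$, Lemma 8(b) applies. ∎

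### 5.4 Proof of Proposition 7

Choose $c_0\in(c_d^*,c)$ with $t=t_d(c_0)<\theta$. By a union bound it suffices to treat one set $\rho_0$ of $d-1$ vertices. Put $V=[n]\setminus\rho_0$. For $\rho\subset\rho_0$ with $|\rho|=j$, let
$$Y_\rho=\{\alpha\subset V:\rho\cup\alpha\in Y\}.$$
These are independent Linial–Meshulam complexes on $V$, of dimension $r=d-j$.

Let $\gamma_{d-1}=\gamma$ be small, and put $\gamma_{j-1}=\gamma'(\gamma_j)/d$. In order of increasing $j$, we construct families $G_\rho\subset B_\rho$ of $r$-subsets of $V$. Write
$$K_\rho=\bigcap_{v\in\rho}B_{\rho-v},\qquad K'_\rho=\bigcap_{v\in\rho}G_{\rho-v},$$
both being complete when $\rho=\emptyset$. W.o.p. the families will satisfy:

1. $|B_\rho\setminus G_\rho|\le\gamma_j|V|^r$.
2. Every cycle on $G_\rho$ lies in $\Lambda(Y_\rho\cap K'_\rho)$.
3. For a constant $a_j\ge1-t$, the intersection of any $i$ of the families $B_\rho$ with $|\rho|=j$ is $a_j^i$-regular.

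At each step we condition on the earlier families and apply Lemma 11. For $j=0$ its hypotheses are clear. For $j\ge1$, the host $K_\rho$ is $a$-regular with $a\ge(1-t)^j>1-j\theta$. Lemma 5 gives $b=ac_0>d\ge c_r^*$. Also $e^{-b(1-t)^r}\le t$, so $t_r(b)\le t$. Property 1 at level $j-1$ bounds $|K_\rho\setminus K'_\rho|$. So the lemma applies. Property 3 follows from Lemma 10(i), with $D$ ranging over intersections of earlier families of the same level.

We claim that every cycle $z=\sum_\rho\rho*z_\rho$, with $z_\rho$ supported on $G_\rho$, lies in $\Lambda(Y)$. Take $\rho$ of largest size with $z_\rho\ne0$. Then $\partial z_\rho=0$, so $z_\rho=\partial y$ with $y$ supported on $Y_\rho\cap K'_\rho$. Subtracting $\pm\partial(\rho*y)$ removes this term. It adds only the terms $\pm(\rho-v)*y$, and $y$ is supported on each $G_{\rho-v}$. Iterating proves the claim.

In particular, the face $\rho_0\cup\{w,w'\}$ is null whenever $w,w'\in G_{\rho_0}$ and $\{w,w'\}\in K'_{\rho_0}$. All but $2\sqrt\gamma\,n$ vertices lie in at most $\sqrt\gamma\,n$ edges of $K_{\rho_0}\setminus K'_{\rho_0}$. If $w\in G_{\rho_0}$ is such a vertex, the ridge $\rho_0\cup\{w\}$ lies in at most $(dt+\gamma+\sqrt\gamma+o(1))n$ non-null faces. As $dt<1/(d+1)$, this ridge is frozen when $\gamma$ is small.

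So at most $(t+\gamma+2\sqrt\gamma+o(1))n\le\theta n$ ridges containing $\rho_0$ are unfrozen. ∎

## 6. The source of torsion

From now on $r=d$. In this section $Y$ is $\theta$-good for a fixed $\theta<1/(d(d+1))$, and $n$ is large. Goodness gives directly:

**(★)** Each ridge lies in at least $n-d-d\theta n$ faces, present or not, whose other ridges are all frozen.

Let $\Lambda_U$ be the projection of $\Lambda(Y)$ to $\mathbb Z^U$.

**Lemma 12.** We have $H_{d-1}(Y;\mathbb Z)\cong\mathbb Z^U/\Lambda_U$, and $\Lambda_U$ contains no coordinate vector. In particular, no face of $Y$ has exactly one ridge in $U$.

*Proof.* Suppose all ridges of a face $\sigma$ are frozen. By the definition of frozen, some $v\notin\sigma$ makes every face of $v*\partial\sigma$ null. So $\sigma$ is null. By Lemma 8(a), every cycle on frozen ridges therefore lies in $\Lambda(Y)$.

The projection from cycles to $\mathbb Z^U$ is onto by (★), and we have just shown that its kernel lies in $\Lambda(Y)$. This gives the isomorphism. If $e_\tau\in\Lambda_U$, then all the faces in (★) for $\tau$ are null. So $\tau$ is frozen, a contradiction. ∎

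Start with the faces of $Y$ that have a ridge in $U$. Repeatedly delete a face having a ridge in $U$ that lies in no other remaining face. Such a deletion does not change the torsion of the cokernel. Let $\Gamma$ be the incidence graph between the remaining faces and their ridges in $U$.

The graph $\Gamma$ has minimum degree at least $2$. The group $T(Y)$ is the direct sum, over the components of $\Gamma$, of the torsion subgroups of their cokernels.

A *band* of length $k$ is a cyclic sequence of distinct ridges $\tau_1,\dots,\tau_k$ such that the sets $\sigma_i=\tau_i\cup\tau_{i+1}$ are distinct faces. Thus it is a cycle in the incidence graph. It is *twisted* if its $2k$ incidence signs sum to $2$ modulo $4$. Equivalently, the $k\times k$ matrix of these signs has cokernel $\mathbb Z/2$.

A graph with even degrees decomposes into cycles. So by (F6), **every component of $\Gamma$ with torsion contains a twisted band.**

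A *Möbius band* is a twisted band on exactly $k+d-2$ vertices in which each $\tau_i$ lies in only two of the faces. We identify it with its set of faces. The $\tau_i$ are its *inner* ridges, and the other ridges of its faces are *outer*. For example, take the triangles $\{i,i+1,i+2\}$, $i\in\mathbb Z/5$, and join each to the same $d-2$ further vertices.

**Lemma 13.**

(a) A twisted band has length $k\ge5$ and at most $k+d-2$ vertices.

(b) For fixed $k$ there are $(1+o(1))\dfrac{W_k\,n^{k+d-2}}{4k\,(d-2)!}$ possible Möbius bands of length $k$. Each has $(d-1)k$ outer ridges, each lying in one of its faces.

(c) If a twisted band in $\Gamma$ has $k+d-2$ vertices and includes all faces of its component, then it is a Möbius band.

*Proof.* (a) Place the vertices of $\tau_1$ in $d$ slots. At each step around the band, put the entering vertex in the slot of the leaving vertex. After $k$ steps the vertices of $\tau_1$ have undergone a permutation $\pi$. Consecutive ridges, oriented by the slots, have opposite signs in the boundary of their face. So the band is twisted exactly when $\pi$ is odd.

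In that case at least two slots change. Every vertex that occupies a changing slot enters at some step, since an initial occupant that leaves must return. So there are at most $k+d-2$ vertices.

Also, two vertices $x,y$ of $\tau_1$ leave and later return. A vertex cannot return at the step after it leaves, since the two faces would coincide. If $k\le4$, this forces $k=4$, with $x,y$ leaving at steps $1,2$ and returning at steps $3,4$. If $x$ returns to its own slot, then $\pi$ is the identity. Otherwise $\sigma_4=\sigma_1$. Hence $k\ge5$.

(b) Suppose a twisted band has exactly $k+d-2$ vertices. Then exactly two slots change, $\pi$ swaps them, and the $k$ entering vertices are distinct. A ridge omitting one of the $d-2$ fixed vertices lies in only one face. We suppress the fixed vertices from the notation.

List the vertices entering the first slot, and then those entering the second, as $x_1,\dots,x_k$. Put $x_0=x_k$. The successive ridges are $x_ix_j$, where $(i,j)$ moves by unit steps from $(0,g_0)$ to $(g_0,k)$. The gap $j-i$ is a $\pm1$ walk in $\{1,\dots,k-1\}$ from $g_0$ to $k-g_0$.

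The third edge of each face is a *rim edge* $x_ix_{i+1}$, and each rim edge occurs once in this role. So the band is Möbius exactly when no $\tau_i$ is a rim edge, that is, when the gap stays in $\{2,\dots,k-2\}$.

Conversely, such a walk with distinct labels gives a Möbius band. Its faces are distinguished by their rim edges, and its inner ridges by $i+j$ modulo $k$. Each Möbius band arises $4k$ times, from the choices of starting ridge, direction and order of the two slots.

(c) Suppose some $\tau_i$ is a rim edge. Start there, and order the slots so that $g_0=1$. The path is then
$$(0,1),\dots,(0,b),(1,b),\dots,(1,k),$$
and distinctness of the faces gives $3\le b\le k-2$. The first $b$ faces form the cone with apex $x_0$ over the polygon $x_1\cdots x_b$. A signed sum of their boundaries cancels the edges $x_0x_j$. Among the remaining ridges, only $x_1x_b$ lies in two faces of the band. The others are frozen, since $\Gamma$ has minimum degree at least $2$. So $\Lambda_U$ contains a coordinate vector, contrary to Lemma 12. ∎

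Call a Möbius band in $Y$ *special* if its inner ridges are unfrozen and its outer ridges are frozen. A special band survives in $\Gamma$. If it is a whole component, it contributes exactly $\mathbb Z/2$ to $T(Y)$.

## 7. Proof of Theorem 3

By Lemma 5, we can choose $\theta>t$ and $\kappa<1$ with $d(d+1)\theta<1$ and $dc\theta<\kappa$. By Proposition 7, w.o.p. $Y$ is $\theta$-good.

For fixed sets $F$ of faces and $A$ of ridges, Harris's inequality gives
$$\mathbb P(F\subset Y,\ A\subset U)\le p^{|F|}\,\mathbb P(A\subset U).\tag{3}$$

### 7.1 The components of $\Gamma$

A *web* of length $f$ consists of distinct faces $\sigma_1,\dots,\sigma_f\in Y$ and ridges $\tau_i\subset\sigma_i$ in $U$, such that each $\tau_i$ with $i\ge2$ lies in an earlier face. An index $i\ge2$ is a *break* unless $\sigma_{i-1}=\tau_{i-1}\cup\tau_i$. The *excess* is $f+d-|\bigcup_i\sigma_i|$, the number of faces that bring no new vertex. A twisted band in $\Gamma$ is a web with no breaks and excess at least $2$.

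Fix $s,x$ and $C$. For $f\le C\log n$, we claim that
$$\mathbb E\,\#\{\text{webs of length }f\text{ with at most }s\text{ breaks and excess at least }x\}=O(\kappa^fn^{d-x}).\tag{4}$$

By (3), it suffices to count the sequences satisfying all conditions except $\sigma_i\in Y$, and to multiply by $p^f$. Suppose $Y$ is $\theta$-good. There are $(f+1)^{O(1)}$ ways to choose the breaks and $x$ indices bringing no new vertex. There are at most $n^d$ choices for $\tau_1$. Given the earlier choices, the number of choices for $(\sigma_i,\tau_{i+1})$ is:

- $O(f^2)$ at the $x$ chosen indices;
- otherwise $O(fn)$, if $i+1$ is a break or $i=f$;
- otherwise at most $d\theta n$, by goodness.

The event that $Y$ is not good contributes only $n^{-\omega(1)}$ to the expectation, because $f=O(\log n)$. This proves (4).

Initial segments of webs are webs. So for large $C$, a.a.s. no web with at most $s$ breaks is longer than $C\log n$. We disregard such webs below.

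*Extension.* Suppose a web lies in a component of $\Gamma$ but omits one of its faces. Add a new face of the component sharing a ridge in $U$ with the web. Leave this face through another ridge in $U$, and continue through new faces until the exit ridge lies in an earlier face. This is possible because the minimum degree is at least $2$. The last face has two old ridges, so it brings no new vertex. We have thus extended the web, adding at most one break and at least one to the excess.

By (4), a.a.s. no web with at most $d+1$ breaks has excess above $d$. Extending repeatedly from a single face shows that the faces of every component form a web of excess at most $d$.

A face bringing a new vertex does not increase the cycle rank of the incidence graph, and any other face increases it by at most $d$. So each component has cycle rank at most $d^2$. Two perfect matchings of a subgraph differ by an element of the binary cycle space. Hence all minors of a component are at most $2^{d^2}$ in absolute value, and its torsion has order at most $2^{d^2}$.

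Now consider either a component with torsion that is not a special band, or a special band that is not a whole component. By Lemma 13 and the extension step, it gives a web with at most one break and excess at least $3$. A web of length $f$ arises at most $f$ times in this way. By (4) and Markov's inequality, a.a.s. there are at most $n^{d-3}\log n$ such objects. For $d=2$ there are therefore none. It remains to count special bands.

### 7.2 Counting special bands

We use the following observation. Suppose a cochain, with values in any abelian group, vanishes on $\Lambda(Y)$ and has support of size $o(n)$. Then its support lies in $U$. Indeed, for a ridge in the support, the cochain is nonzero on the boundary of all but $o(n)$ faces containing that ridge.

Suppose $\tau$ is not $R$-supported and its depth-$R$ neighbourhood is a tree. Then there is an integer cochain $f_\tau$, supported in that neighbourhood, that vanishes on $\Lambda(Y)$ and has $f_\tau(\tau)=1$. To construct it, choose in each child face a ridge that is not $(R-1)$-supported, give that ridge the cancelling value $\pm1$, and recurse.

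Hence a given ridge is frozen but not $R$-supported with probability $o(1)$. By Proposition 7 and symmetry, it is frozen with probability at least $1-t-o(1)$. So being frozen and being $R$-supported differ with probability at most $q_R-(1-t)+o(1)$.

Fix boundedly many vertex-disjoint Möbius bands of bounded lengths $k_1,\dots,k_s$. Let $Y^+$ be $Y$ with their faces added. It has the law of $Y$ conditioned to contain them. Outside an event whose probability tends to zero as $n\to\infty$ and then $R\to\infty$, the ridges of the bands have disjoint tree neighbourhoods in $Y$ of size at most $\log n$, and each ridge has one of two types:

- *type 1:* it is $R$-supported and frozen in $Y$, and so frozen in $Y^+$;
- *type 0:* it is not $R$-supported in $Y$, and has a cochain $f_\tau$.

We claim that a band is then special in $Y^+$ exactly when its inner ridges have type 0 and its outer ridges have type 1. An inner ridge of type 1 prevents it from being special. So suppose all inner ridges have type 0. The sum of their cochains modulo $2$ vanishes on $\Lambda(Y^+)$, so they are unfrozen in $Y^+$. If an outer ridge $\tau'$ also has type 0, a suitable combination $\sum_i\pm f_{\tau_i}\pm2f_{\tau'}$ vanishes on $\Lambda(Y^+)$, so $\tau'$ is unfrozen too. This proves the claim.

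The types are asymptotically independent. So the conditional probability that all the bands are special tends to
$$\prod_{i=1}^s\big(t(1-t)^{d-1}\big)^{k_i}.\tag{5}$$

Let $S_h$ count the special bands of length at most $h$, and let $\lambda_h$ be the corresponding partial sum of $\lambda$. By Lemma 13(b) and (5), vertex-disjoint tuples contribute $(1+o(1))(\lambda_hn^{d-2})^s$ to the $s$th factorial moment of $S_h$.

To handle overlaps, add bands one at a time. If a band shares some but not all of its faces with earlier bands, each maximal run of new faces adds fewer vertices than faces. This is because the run begins and ends at distinct old ridges.

Let $d=2$. A band sharing no face adds at most as many vertices as faces, and strictly fewer if it shares a vertex. The first band that meets earlier ones is not contained in their union. So any overlapping tuple of distinct bands has more faces than vertices, and such tuples contribute $O(1/n)$. Hence $S_h$ converges in law to $\mathrm{Poisson}(\lambda_h)$.

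Let $d\ge3$. Pairs sharing a face contribute $O(n^{d-2})$ to the second moment, and other overlapping pairs contribute $O(n^{2d-5})$. Hence $S_h/n^{d-2}\to\lambda_h$ in probability.

Finally, by (4), the expected number of special bands of length between $h$ and $C\log n$ is $O(\kappa^hn^{d-2})$. Letting $h\to\infty$ completes the proof. ∎

## 8. Proof of Theorem 4

By passing to subsequences and using Theorem 3, we may assume $c=np\to\infty$.

**A first bound on $U$.** Couple $Y\supset Y_0\cup Y_1$, where $Y_0,Y_1$ are independent with face probabilities $(d+2)/n$ and $(c-d-2)/n$. W.o.p. $Y_0$ is $\theta_0$-good for a fixed $\theta_0<1/(d(d+1))$.

Condition on such a $Y_0$. By (★), each $\tau\in U(Y_0)$ lies in at least $n/2$ faces whose other ridges are frozen in $Y_0$. These sets of faces are disjoint for different $\tau$. By Lemma 12, $\tau$ is frozen in $Y$ if one of its faces lies in $Y_1$. So $U(Y)$ is contained in a random set that includes each ridge independently with probability $e^{-c/3}$.

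If $c\ge4d\log n$, then a.a.s. $U=\emptyset$ and $T(Y)=0$, while $\mu\to0$. So assume $c\le4d\log n$. By Chernoff's bound, w.o.p. $Y$ is $c^{-2}$-good. Also, for every set $A$ of ridges,
$$\mathbb P(A\subset U)\le e^{-c|A|/3}+n^{-\omega(1)}.\tag{6}$$

**A sharp bound for bounded $A$.** Let $Y^A$ be $Y$ with all faces containing a member of $A$ removed. It has the law of $Y$ conditioned on an event of probability $n^{-O(1)}$. So w.o.p. it is $c^{-2}$-good. The members of $A$ are unfrozen in $Y^A$, since they lie in none of its faces.

For $\tau\in A$, let $F_\tau$ be the set of faces containing $\tau$ whose other ridges are frozen in $Y^A$. These faces contain no other member of $A$, and their presence in $Y$ is independent of $Y^A$. By (★), $|F_\tau|\ge n-d-dn/c^2$. If one of them is present, then $\tau$ is frozen in $Y$. Therefore
$$\mathbb P(A\subset U)\le(1+o(1))e^{-c|A|}.\tag{7}$$

**No torsion when $\mu\to0$.** It suffices to exclude twisted bands in $\Gamma$. For large $n$ we have $dc\le e^{c/12}$. Put $k_0=\lceil4(d+1)\log n/c\rceil$, so that $(dc)^{k_0}=n^{O(1)}$.

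A band longer than $k_0$ contains a path with $k_0$ faces. By (3) and (6), the expected number of such paths with all ridges in $U$ is at most $n^de^{-ck_0/4}+o(1)=o(1)$.

By Lemma 13(a), at least two steps of a twisted band bring no new vertex. So there are $O(k^4d^kn^{k+d-2})$ possible twisted bands of length $k$, and none for $k<5$. By (3) and (7), the lengths $5\le k\le20$ contribute $O(\mu)$ to their expected number in $\Gamma$. By (3) and (6), the lengths $20<k\le k_0$ contribute
$$O\Big(n^{d-2}\sum_{k>20}k^4e^{-ck/4}\Big)+o(1)=O(\mu)+o(1).$$
Thus $\mathbb P(T(Y)\ne0)=O(\mu)+o(1)$.

**Torsion otherwise.** Let $S$ count the special bands of length $5$ whose inner ridges lie in no other face of $Y$. When $Y$ is good, each such band is a component of $\Gamma$ and contributes $\mathbb Z/2$.

A given band is present, with no other face on its inner ridges, with probability $(1+o(1))p^5e^{-5c}$. Let $A$ be the set of all its ridges. Conditioning on this event affects neither $Y^A$ nor the faces in $F_\tau$ for outer $\tau$. So the outer ridges are all frozen with conditional probability $1-o(1)$. By Lemma 13(b),
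$$\mathbb ES=(1+o(1))\frac{\mu}{10\,(d-2)!}.$$

If two bands counted by $S$ share a face, they share its two unfrozen ridges. If they share an inner ridge, they share both faces containing it. So distinct bands share neither a face nor an inner ridge, and $\mathbb E[S(S-1)]\le(1+o(1))(\mathbb ES)^2$. By Cauchy–Schwarz,
$$\mathbb P(S>0)\ge(1-o(1))\frac{\mathbb ES}{1+\mathbb ES}.$$
This is bounded away from $0$ when $\mu$ is, and it tends to $1$ when $\mu\to\infty$. ∎

## References

- [AL1] L. Aronshtam, N. Linial, *When does the top homology of a random simplicial complex vanish?*, Random Structures Algorithms 46 (2015).
- [AL2] L. Aronshtam, N. Linial, *The threshold for d-collapsibility in random complexes*, Random Structures Algorithms 48 (2016).
- [ALLM] L. Aronshtam, N. Linial, T. Łuczak, R. Meshulam, *Collapsibility and vanishing of top homology in random simplicial complexes*, Discrete Comput. Geom. 49 (2013).
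- [BBLM] S. Boucheron, O. Bousquet, G. Lugosi, P. Massart, *Moment inequalities for functions of independent random variables*, Ann. Probab. 33 (2005).
- [BLS] C. Bordenave, M. Lelarge, J. Salez, *Matchings on infinite graphs*, arXiv:1102.0712.
- [Ca] P. Camion, *Characterization of totally unimodular matrices*, Proc. Amer. Math. Soc. 16 (1965).
- [CDD] N. Creignou, H. Daudé, O. Dubois, *Approximating the satisfiability threshold for random k-XOR-formulas*, arXiv:cs/0106001.
- [CEGHR] A. Coja-Oghlan, A. Ergür, P. Gao, S. Hetterich, M. Rolvien, *The rank of sparse random matrices*, arXiv:1906.05757.
- [HKP] C. Hoffman, M. Kahle, E. Paquette, *The threshold for integer homology in random d-complexes*, Discrete Comput. Geom. 57 (2017).
- [LP] N. Linial, Y. Peled, *On the phase transition in random simplicial complexes*, Ann. of Math. 184 (2016).
- [ŁP] T. Łuczak, Y. Peled, *Integral homology of random simplicial complexes*, Discrete Comput. Geom. 59 (2018).
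- [M1] A. Mészáros, *The 2-torsion of determinantal hypertrees is not Cohen–Lenstra*, Israel J. Math.
- [M2] A. Mészáros, *Using dense graph limit theory to count cocycles of random simplicial complexes*, arXiv:2509.06559.
- [MW] R. Meshulam, N. Wallach, *Homological connectivity of random k-dimensional complexes*, Random Structures Algorithms 34 (2009).
- [N] A. Newman, *Abelian groups from random hypergraphs*, arXiv:2111.10641.
- [NP] A. Newman, E. Paquette, *The integer homology threshold in $Y_d(n,p)$*, arXiv:1808.10647.
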